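\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=2cm,right=2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\vr}{\varrho}
\newcommand{\vt}{\vartheta}
\newcommand{\ep}{\varepsilon}
\newcommand{\vu}{\mathbf u}
\newcommand{\Div}{{\rm div}_x}
\newcommand{\dy}{\,{\rm d}y}
\newcommand{\dt}{\,{\rm d}t}
\newcommand{\dx}{\,{\rm d}x}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\wo}{w^{\rm old}}
\newcommand{\wn}{w^{\rm new}}
\newcommand{\ddt}{\frac{\rm d}{{\rm d}t}}

\begin{document}

\title{Non-existence of the vanishing dissipation limit\\ for the Navier--Stokes--Fourier system}
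\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the unforced Navier--Stokes--Fourier system for a perfect gas. Given any sequence of viscosity and heat conductivity coefficients tending to zero, we construct a dense set of planar initial data for which the solutions do not converge, even in the sense of distributions and on arbitrarily short time intervals. The data are independent of the index of the sequence, have finite energy and entropy, and contain no vacuum. Different subsequences generate different Young measures. Convergence is restored neither by Ces\`aro averaging nor by perturbing the data with a prescribed vanishing amplitude. Thus physical dissipation is not a selection principle for the complete Euler system in the finite energy class.
\end{abstract}

\section{Introduction}

We consider the \emph{Navier--Stokes--Fourier system} for the density $\vr$, the velocity $\vu$ and the temperature $\vt$ of a gas subject to no external force or heat source:
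\begin{align}
\partial_t\vr+\Div(\vr\vu)&=0,\label{i1}\\
\partial_t(\vr\vu)+\Div(\vr\vu\otimes\vu)+\nabla_xp&=\Div\mathbb S,\label{i2}\\
\partial_t(\vr e)+\Div(\vr e\vu)+\Div\mathbf q&=\mathbb S:\nabla_x\vu-p\,\Div\vu.\label{i3}
\end{align}
The gas obeys the Boyle--Mariotte law,
\begin{equation}\label{i4}
p=\vr\vt,\quad e=c_v\vt,\quad s=c_v\log\vt-\log\vr,\quad \gamma=1+1/c_v\in(1,2).
\end{equation}
The dissipative fluxes are
\[
\mathbb S=\mu\Big(\nabla_x\vu+\nabla_x^t\vu-\frac23\Div\vu\,\mathbb I\Big)+\mu_b\Div\vu\,\mathbb I,\qquad
\mathbf q=-\omega\vt\nabla_x\vt,
\]
with constants $\mu,\omega>0$, $\mu_b\ge0$. Setting these constants to zero gives the complete Euler system.

Entropy solutions of the Euler system are not unique, see e.g.\ \cite{FKKM} and the survey \cite{Fe}. A natural remedy is to accept only what arises in the vanishing dissipation limit. B\v rezina and Feireisl \cite{BF} proved, under constitutive hypotheses that exclude \eqref{i4}, that weak solutions of a Navier--Stokes--Fourier system have a \emph{subsequence} generating a dissipative measure--valued solution of the Euler system. The whole family converges as long as the Euler system has a smooth solution. This leaves the basic question whether the limit exists in general, or whether it depends on the subsequence.

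Uniqueness of the limit is known for several classes of non-smooth data. These include small $BV$ data \cite{CKV} and planar shocks \cite{CCVW} in barotropic models, and entropy waves for the full system \cite{FLV}. Lack of selection is known for passive scalars \cite{AV,CCS,HT} and for forced incompressible flows \cite{ACM,BCCDS}, where a prescribed velocity field or force drives the small scales. We know of no published counterexample for \eqref{i1}--\eqref{i3}. It has also been proposed that averages may converge when individual approximations do not, the average being taken over perturbations of the data \cite{FKMT} or along the sequence \cite{FLM}.

Our main result, Theorem \ref{T1}, gives a negative answer on both points. \emph{For every sequence of transport coefficients tending to zero, there is a dense set of planar initial data for which the densities do not converge in the sense of distributions on any time interval $(0,\tau)$. The same holds for their Ces\`aro means, and for all perturbations of the data of a prescribed vanishing size.} The data have finite energy and entropy and no vacuum, but they are unbounded near one plane. We do not know whether bounded data can behave in this way.

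The data contain infinitely many triples of dense cold slabs, separated by light hot gas and rapidly decreasing in size. Each triple moves like three elastic particles heading for an almost simultaneous collision. The outcome depends on the order of two binary collisions, and this order depends on whether the triple has been hit by a slab of the next smaller one. In this way one bit of information travels from arbitrarily small scales to a fixed scale in finite time. The bit is set by the viscosity. An oscillation of the transverse velocity is inert if the viscosity is very small, and it turns into heat at once if the viscosity is large for its wavelength.

The sensitivity of triple collisions is classical, and collisions are used to produce non-uniqueness for particle models in \cite{BN,DX}. Lacunary sequences of viscosities and passively transported velocity components appear in \cite{BCCDS,CCS}. We also use the impulse function of Kazhikhov and Shelukhin \cite{KS} and a variant of the relative energy method of Dafermos \cite{Da}. Our variant compares the gas directly with a system of point masses. It loses only a power of the compression ratio, which is what keeps the entropy of the data finite.

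Section \ref{P} collects the uniform bounds and analyses the point masses. Section \ref{V} contains the construction and the main theorem. In Section \ref{W} we pass from strong solutions to weak solutions attaining the singular datum exactly.

\section{Preliminary results}\label{P}

\subsection{Lagrangian variables}

We consider flows depending only on $t$ and $x=x_1$, between two insulating no-slip walls, with unit mass per unit area. Let $y\in(0,1)$ be the mass coordinate and set
\[
v=1/\vr,\quad u=u_1,\quad w=u_2+{\rm i}u_3,\quad \nu=\tfrac43\mu+\mu_b,\quad \ep=(\nu,\mu,\omega).
\]
The position of a particle is $X(t,y)=\int_0^yv(t,\cdot)$, and $X_t=u$. The system reads
\begin{equation}\label{L}
\begin{gathered}
v_t=u_y,\qquad u_t+p_y=\Big(\frac{\nu u_y}v\Big)_y,\qquad w_t=\Big(\frac{\mu w_y}v\Big)_y,\\
c_v\vt_t+pu_y=\frac{\nu u_y^2+\mu|w_y|^2}v+\Big(\frac{\omega\vt\vt_y}v\Big)_y,\qquad p=\frac\vt v,
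\end{gathered}
\end{equation}
with $u=w=\vt_y=0$ at $y=0,1$. The entropy $s=c_v\log\vt+\log v$ satisfies
\begin{equation}\label{S}
s_t=\Big(\frac{\omega\vt_y}v\Big)_y+\frac{\nu u_y^2+\mu|w_y|^2+\omega\vt_y^2}{v\vt}.
\end{equation}
We work on the time interval $[0,1]$ and assume $|\ep|\le1$. As a function of $x$, the density is extended by zero outside the gas.

\subsection{Strong solutions}

Let $\mathcal X$ be the set of states $\cU=(v,u,w,\vt)$ with $v,\vt>0$ and
\[
v,\vt\in L^1(0,1),\qquad \log v,\ u,\ w,\ \log\vt\in L^2(0,1).
\]
The distance on $\mathcal X$ is the sum of the norms of the differences of these six functions. A state is \emph{regular} if $v,\vt\in H^1$ are positive on $[0,1]$ and $u,w\in H^1_0$.

We use the following case of the theorem of Huang, Shi and Sun \cite{HSS} (no magnetic field, constant viscosities, conductivity exponent one). \emph{For every regular initial state, \eqref{L} has a unique global strong solution. On bounded time intervals, $v$ and $\vt$ are bounded above and away from zero, $\cU\in L^\infty_tH^1_y$, $\cU_t\in L^2_{t,y}$, and $u,w,\vt\in L^2_tH^2_y$.}

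\begin{Definition}
Let $\cU_0=(v_0,u_0,w_0,\vt_0)\in\mathcal X$ with $v_0$ bounded, and let $0<\delta\le1$. A \emph{$\delta$-solution} is a strong solution whose regular initial state satisfies
\[
{\rm dist}(\cU(0),\cU_0)\le\delta,\qquad \tfrac12v_0\le v(0)\le2\sup v_0 .
\]
\end{Definition}

Below, $v_0$ is a step function whose steps accumulate at one point. Replacing it by $\sup v_0$ near that point and smoothing its jumps from above, we see that $\delta$-solutions exist for every $\delta$.

\subsection{Uniform bounds}

Define the \emph{impulse}
\[
I(t,y)=\int_0^t\Big(p-\frac{\nu u_y}v\Big)\dt' .
\]
It satisfies
\begin{equation}\label{I}
I_y=u(0)-u,\qquad \int_0^tp\dt'=I+\nu\log\frac v{v(0)} .
\end{equation}

\begin{Lemma}\label{L1}
Every $\delta$-solution has the following properties. The constant $C$ depends only on $\gamma$ and on upper bounds for $\sup v_0$ and ${\rm dist}(\cU_0,(1,0,0,1))$.
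\begin{itemize}
\item[\rm(a)] $\displaystyle\sup_t\int_0^1(v+|\log v|+u^2+|w|^2+\vt)\dy+\iint\Big(p+\frac{\nu u_y^2+\mu|w_y|^2+\omega\vt_y^2}{v\vt}\Big)\dy\dt\le C$.
\item[\rm(b)] $\|X(t)-X(0)\|_2\le Ct$ and $\|X(t)-X(0)\|_\infty\le Ct^{2/3}$.
\item[\rm(c)] $|I|\le C$, and $I(t_2,y)-I(t_1,y)\ge-C\nu^{1/3}$ for $t_1\le t_2$. If $y$ lies in a closed interval of length $\tau^{1/2}$ on which $v_0\ge c_0$ a.e., where $c_0\le1$, then $|I(t,y)|\le C\tau^{1/4}/c_0$ for $t\le\tau$.
\item[\rm(d)] For $\zeta\in C_c^\infty(0,1)$ and $t_1\le t_2$,
\[
\Big[\int\zeta^2s\dy\Big]_{t_1}^{t_2}\ge-C\omega\|\zeta'\|_\infty^2,\qquad
\Big|\Big[\int\zeta w\dy\Big]_{t_1}^{t_2}\Big|\le C\mu^{1/2}\|\zeta'\|_\infty .
\]
\end{itemize}
\end{Lemma}

\begin{proof}
The volume $\int v$ and the energy $\int(\frac12u^2+\frac12|w|^2+e)$ are conserved. Since $s\le e+v$, integrating \eqref{S} bounds the entropy production and gives $\int s\ge-C$. This proves (a) except for the term $p$.

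The first bound in (b) follows from $X_t=u$. As $X$ increases in $y$ and $v(0)\le C$, averaging over $(y,y+\rho)$ gives
\[
X(t,y)-X(0,y)\le Ct\rho^{-1/2}+C\rho .
\]
Near a wall we use instead that the wall does not move. The lower bound is symmetric, and $\rho=t^{2/3}$ yields (b).

By \eqref{I}, $I$ is uniformly $\frac12$-H\"older in $y$. For Lipschitz $\chi$ with $0\le\chi\le1$,
\begin{gather*}
\ddt\int\chi Iv\dy=\int\big(\chi\vt+\nu\chi'u-(\chi I)_yu\big)\dy,\\
\int\chi I\,(v-v(0))\dy=-\int(\chi I)_y\,(X-X(0))\dy .
\end{gather*}
Hence $|\int\chi Iv(0)\dy|\le Ct\,(1+\|\chi'\|_2+\|\chi'\|_2\sup|I|)$. The choice $\chi=1$ gives $|I|\le C$, and then \eqref{I} bounds $\iint p$. A hat function on the given interval of length $\tau^{1/2}$ gives the last claim of (c). Since $p>0$, averaging \eqref{I} over an interval of length $\rho$ gives
\[
I(t_2,y)-I(t_1,y)\ge-C\nu/\rho-C\rho^{1/2},
\]
and we take $\rho=\nu^{2/3}$.

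Finally, \eqref{S} implies $\ddt\int\zeta^2s\ge-\omega\int|\zeta'|^2p$. Also $\iint\mu|w_y|/v\le C\mu^{1/2}$, by (a) and the Cauchy--Schwarz inequality. This proves (d).
\end{proof}

\begin{Remark}
In the same way, all three fluxes $\nu u_y/v$, $\mu w_y/v$, $\omega\vt_y/v$ are $O(|\ep|^{1/2})$ in $L^1$. So the solutions are consistent approximations of the Lagrangian Euler system with the entropy inequality and total energy balance, at any relative rates of $\nu,\mu,\omega$.
\end{Remark}

\subsection{A system of point masses}\label{ODE}

Consider $d$ masses $M_i$ at positions $Y_1<\dots<Y_d$, with velocities $U_i$ and gaps $l_j=Y_{j+1}-Y_j$, obeying
\begin{equation}\label{N}
M_i\dot U_i=P_{i-1}-P_i,\qquad P_j=-W_j'(l_j),\qquad W_j(l)=h_jl^{1-\gamma},\qquad P_0=P_d=0 .
\end{equation}
Set
\[
V^+=\big(-\tfrac54,\tfrac14,\tfrac12\big),\qquad V^-=\big(-\tfrac12,-\tfrac14,\tfrac54\big),\qquad
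(\ell_1,\ell_2,\ell_3)=\big(1-\tfrac r8,\,1,\,\tfrac1{16}\big),
\]
where $r>0$ is small. The first three masses are $1,3,1$, their initial velocities are $1,0,-1$, and $l_j(0)=\ell_j$. For each sign $\pm$ there are two cases, with a small parameter $\Delta$.
\begin{itemize}
\item[(A)] $d=4$, $M_4=r=\Delta$, $U_4(0)=V_1^\pm$, and $h_1=h_2=h_3=r^2$.
\item[(B)] $d=3$, $r\le\Delta^2$, and $(h_1,h_2)=(\Delta,\Delta^2)$ for the sign $+$, $(h_1,h_2)=(\Delta^2,\Delta)$ for the sign $-$.
\end{itemize}

\begin{Lemma}\label{L2}
Let $\beta=2/\gamma-1\in(0,1)$ and $\Lambda=\sum_j1/l_j$. For small $\Delta$, on the time interval $[0,\frac{11}{10}]$,
\[
|U_i|\le2,\quad l_j\le2,\quad W_j(l_j)\le C,\quad |\dot U_i|\le C\Lambda,\quad \int\Lambda\dt\le C\log(1/\Delta),
\]
and $U_4<V_2^\pm$ in case {\rm(A)}. Moreover, as $\Delta\to0$,
\[
U_i(\tfrac{11}{10})=V_i^\pm+O(\Delta^\beta)\quad(i\le3),\qquad Y_1(\tfrac{11}{10})-Y_1(0)=1+\tfrac1{10}V_1^\pm+o(1).
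\]
\end{Lemma}

\begin{proof}
In both cases $\Delta^2\le h_j\le\Delta\min(M_j,M_{j+1})$. Put $l_*=\Delta^{1+\beta}$, so that $\Delta l_*^{1-\gamma}=\Delta^\beta$. The motion consists of pieces of two kinds.

\emph{Flights.} Suppose that all gaps stay at least $l_*$ and that at the start all $|\dot l_j|\ge\frac15$. As long as all $|\dot l_j|\ge\frac1{10}$, each velocity changes by at most $C\Delta\int_{l_*}^\infty l^{-\gamma}\,{\rm d}l=C\Delta^\beta$. This bound therefore holds throughout the flight, which contributes $O(\log(1/\Delta))$ to $\int\Lambda$.

\emph{Rebounds.} Suppose that a gap $l=l_j$ decreases to $l_*$ with speed in $[\frac15,2]$ while the others are at least $c\Delta$. Then
\[
\ddot l=-\Phi'(l)+f,\qquad \Phi=(M_j^{-1}+M_{j+1}^{-1})W_j,\qquad \Phi(l_*)\le2\Delta^\beta,\qquad |f|\le C\Delta^\beta/l_* .
\]
Over a time $O(l_*)$, the quantity $\frac12\dot l^2+\Phi(l)$, the centre of mass velocity of the pair and the remaining velocities change by $O(\Delta^\beta)$. The other gaps change by $O(l_*)$. While $l\le l_*$,
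\[
\ddt(l\dot l)=\dot l^2+(\gamma-1)\Phi(l)+lf\ge c .
\]
Hence $l$ returns to $l_*$ after a time $O(l_*)$, and the velocities obey the law of elastic collision up to $O(\Delta^\beta)$. Also $\Phi(l)\le C$, which gives $|\dot U_i|\le C\Lambda$. If $t_c$ is the time of closest approach, then $l\ge c\max(|t-t_c|,\Delta^{2/(\gamma-1)})$. So a rebound also contributes $O(\log(1/\Delta))$ to $\int\Lambda$.

\emph{Order of the rebounds.} In case (A) with the sign $+$, the fourth mass rebounds from the third at time $\frac14+o(1)$, and $U_4$ increases from $-\frac54$ to $-\frac34+o(1)$. With the sign $-$ the third gap opens, and $U_4=-\frac12+o(1)$.

Let $t_1=1+o(1)$ be the first time at which $\min(l_1,l_2)=l_*$, and let $D=l_1-l_2$. Since $\ddot D=\frac53(P_1-P_2)+P_3$ and $\dot D(0)=0$,
\[
D(t_1)=-\frac r8+\int_0^{t_1}(t_1-t)\Big(\frac53(P_1-P_2)+P_3\Big)\dt .
\]
For $j=1,2$ we have $c(t_1-t)\le l_j\le1$. As $\gamma<2$, the integral $\int_0^{t_1}(t_1-t)P_j\dt$ lies between $ch_j$ and $Ch_j$. In case (A),
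\[
\int_0^{t_1}(t_1-t)P_3\dt=r\int_0^{t_1}(U_4-U_4(0))\dt,
\]
which is $\frac38r+o(r)$ for the sign $+$ and $o(r)$ for the sign $-$. In all cases, $c\Delta\le\pm D(t_1)\le C\Delta$.

Thus the second gap closes first for the sign $+$, and the first gap for the sign $-$. The other gap closes after a further time comparable to $\Delta$. Up to $O(\Delta^\beta)$, the velocities change as follows:
\[
(1,0,-1)\to(1,-\tfrac12,\tfrac12)\to V^+,\qquad (1,0,-1)\to(-\tfrac12,\tfrac12,-1)\to V^- .
\]
In every flight all relative velocities have modulus between $\frac14-o(1)$ and $\frac74+o(1)$. After the last rebound the first two gaps open, and the third stays above $\frac1{16}-o(1)$ until $t=\frac{11}{10}$. All the assertions follow.
\end{proof}

\section{Solutions in the vanishing dissipation limit}\label{V}

\subsection{Initial data}

Fix a \emph{background} state $\bar\cU$ such that $\bar v,\bar u,\bar\vt$ are step functions, $\bar w\in C_c^\infty(0,1)$, and $\bar\cU=(1,0,0,1)$ near some point $y_*\in(0,1)$. Such states are dense in $\mathcal X$. From now on $C$ and $c$ depend only on $\gamma$ and $\bar\cU$.

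Let $q>3$ be a constant of this kind, to be fixed in Section \ref{RE}. Put $a=2q/\beta$ and $b=2aq+1$. For a small $m_0>0$ define
\[
m_{k+1}=m_k^b,\quad r_k=\frac{m_{k+1}}{m_k},\quad L_k=m_{k+2}^5,\quad
\tau_k=\frac{11}{10}\sum_{i\ge k}L_i,\quad y_k=y_*-5\sum_{i\ge k}m_i .
\]
We take $m_0$ as small as needed, depending on $q$ and $\bar\cU$. In particular, with $L_{-1}=1$,
\begin{equation}\label{sc}
\tau_k\le2L_k,\qquad \tau_k^{1/2}\le L_{k-1}/16,\qquad (k+1)\big(L_k^{1/4}+L_k^{2/3}/L_{k-1}\big)\le m_{k+2}.
\end{equation}

Outside $[y_0,y_*]$ we let $(v_0,u_0,\vt_0)$ equal the background. The interval $(y_k,y_{k+1})$ is called \emph{stage $k$}. It is divided into three consecutive \emph{blocks} of lengths $m_k,3m_k,m_k$, on which $u_0=1,0,-1$. With $\ell_j$ as in Section \ref{ODE} for $r=r_k$, the $j$-th block has two parts.
\begin{itemize}
\item Its right end, of length $\ell_jL_k$, is a \emph{cushion}. There $v_0=1$, and $\vt_0$ is the constant for which the internal energy of the cushion is $m_kr_k^2\ell_j^{1-\gamma}$.
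\item The rest is a \emph{slab}, where $v_0=\vt_0=L_k^2$.
\end{itemize}
Slabs, cushions, and the intervals outside $[y_0,y_*]$ on which $(\bar v,\bar u,\bar\vt)$ is constant are called \emph{layers}. We write $X_0(y)=\int_0^yv_0$.

On stage $k$, both $|\log v_0|$ and $|\log\vt_0|$ are at most $Cb^2|\log m_k|$. Hence $\cU_0\in\mathcal X$, and $\cU_0\to\bar\cU$ as $m_0\to0$ provided $w_0\to\bar w$ in $L^2$. The constants of Lemma \ref{L1} are thus uniform.

Choose smooth functions $\psi_k:\mathbb R\to[0,1]$ with $\psi_k=1$ for $x\le X_0(y_k)+0.90L_k$ and $\psi_k=0$ for $x\ge X_0(y_k)+0.92L_k$. Our test functions are
\[
\varphi_k=\frac4{m_k}\Big(\psi_k-y_k-\frac{m_k}2\Big).
\]
It remains to choose $w_0$. This is done by iterating the following statement, whose proof occupies Sections \ref{IE}--\ref{RE}.

\begin{Proposition}\label{P1}
Let $N\ge1$ and a sign $\pm$ be given. Let $\wo\in C_c^\infty(0,1)$ vanish on $[y_N,y_*]$ and satisfy $\|\wo-\bar w\|_2\le1$. Then there is $\delta_*>0$ with the following property.

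For every finite set $\mathcal E$ of coefficients with $|\ep|\le\delta_*$, there is a smooth function $\wn$, compactly supported in stage $N$, with $\|\wn\|_2^2\le m_N$, such that if
\[
\|w_0-\wo-\wn\|_2\le\delta_*,\qquad \ep\in\mathcal E,
\]
then every $\delta_*$-solution satisfies
\begin{equation}\label{out}
\pm\int\varphi_k(x)\,\vr(\tau_k,x)\dx\ge1\qquad\mbox{for all }k\le N .
\end{equation}
\end{Proposition}

We take $\delta_*\le L_N^3$ and decrease it finitely many times, depending only on the data fixed before $\mathcal E$.

\subsection{Internal energy of the layers}\label{IE}

Let $h_1,h_2$ be as in case (B) with $\Delta=m_N^a$ and the given sign. The first two cushions of stage $N$ are called \emph{heated}. On the $j$-th of them let $\vt^*\ge\vt_0$ be the constant temperature corresponding to the internal energy $m_Nh_j\ell_j^{1-\gamma}$. On all other layers put $\vt^*=\vt_0$. For a layer $\Pi$ write
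\[
E_\Pi=\int_\Pi c_v\vt^*\dy,\qquad |\Pi|_t=\int_\Pi v(t)\dy,\qquad |\Pi|_0=\int_\Pi v_0\dy .
\]
We claim that, for all layers of the background and of the stages $k\le N$,
\begin{equation}\label{E}
\int_\Pi e(t)\dy\ge(1-L_N)\,E_\Pi\Big(\frac{|\Pi|_t}{|\Pi|_0}\Big)^{1-\gamma},\qquad \tau_{N+1}\le t\le1 .
\end{equation}
Let $s^*=c_v\log\vt^*+\log v_0$. Choose cut-offs $\zeta_\Pi\in C_c^\infty(\Pi)$ with $0\le\zeta_\Pi\le1$, each supported on an interval and sufficiently close to $1$ in $L^1(\Pi)$. By Jensen's inequality with the weight $\zeta_\Pi^2$, there is $\eta_0=\eta_0(N)>0$ such that \eqref{E} follows from
\begin{equation}\label{E2}
\int\zeta_\Pi^2\,s(t)\dy\ge\int\zeta_\Pi^2\,s^*\dy-\eta_0 .
\end{equation}
For the layers that are not heated, \eqref{E2} follows from Lemma \ref{L1}(d) if $\delta_*$ is small. For the heated ones, the same lemma shows that it suffices to prove \eqref{E2} with $\eta_0/2$ at a single time $t_*\le\tau_{N+1}$.

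\subsection{The initial layer}

Choose a real smooth function $\alpha$, compactly supported in the heated cushions, with $\frac12\alpha^2\le c_v(\vt^*-\vt_0)$ and with equality on the supports of their cut-offs. Set
\[
\wn=\alpha\,{\rm e}^{{\rm i}Ky},\qquad \tilde w={\rm e}^{-\mu K^2t}\wn,\qquad t_*=1/K .
\]
Then $\|\wn\|_2^2\le Cm_N^{1+a}\le m_N$. Fix $\ep\in\mathcal E$. In this subsection, $o(1)$ tends to zero as $K\to\infty$, uniformly over the solutions considered. The constants $C_N$ may depend on $N$ and $\alpha$, but not on $\ep$ or $K$.

Let $\Pi$ be a heated cushion and $t\le t_*$. By Lemma \ref{L1}(c), $I=o(1)$ on $\Pi$. So \eqref{I} gives $v\ge(1-o(1))v(0)\ge\frac14$ there. Together with Lemma \ref{L1}(b) and \eqref{I}, this yields
\begin{equation}\label{b1}
\int_\Pi|v-v(0)|\dy=o(1),\qquad \int_0^{t_*}\!\!\int_\Pi p\dy\dt=o(1),\qquad
\int_\Pi\frac{(1-v)^2}v\dy\le C\delta_*+o(1).
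\end{equation}
On the support of $\wo$ we have the lower bound $v\ge\frac12{\rm e}^{-C/\nu}v_0$, which is positive and independent of $K$.

The function $f=w-\wo-\tilde w$ satisfies $\|f(0)\|_2\le2\delta_*$ and
\[
f_t=\mu\Big(\frac{f_y+\wo_y+(1-v)\tilde w_y}v\Big)_y+\mu\tilde w_{yy}-\tilde w_t .
\]
The norm of $\mu\tilde w_{yy}-\tilde w_t$ in $L^1_tL^2_y$ is $o(1)$, and $\mu\int\|\tilde w_y\|_\infty^2\dt\le C_N$ for large $K$. Testing with $f$ and using \eqref{b1}, we get
\[
\mu\int_0^{t_*}\!\!\int\frac{|f_y|^2}v\dy\dt\le C_N\delta_*+o(1).
\]
Let $\zeta=\zeta_\Pi$. The heating rates $A=\mu|w_y|^2/v$ and $\tilde A=\mu|\tilde w_y|^2$ therefore satisfy
\begin{equation}\label{b2}
\int_0^{t_*}\!\!\int\zeta^2|A-\tilde A|\dy\dt\le C_N\delta_*^{1/2}+o(1).
\end{equation}

On the support of $\zeta$, the function $\tilde\vt=\vt_0+c_v^{-1}\int_0^t\tilde A$ is independent of $y$, and $\tilde\vt(t_*)=\vt^*+o(1)$. Since $\nu u_y^2/(v\vt)-u_y/v\ge-p/(4\nu)$, we have
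\[
c_v(\log\vt)_t\ge\Big(\frac{\omega\vt_y}v\Big)_y+\frac{\omega\vt_y^2}{v\vt}+\frac A\vt-\frac p{4\nu}.
\]
Multiply this by $\zeta^2G'(\log(\tilde\vt/\vt))$, where $G$ is a smooth convex approximation of the positive part that vanishes on $(-\infty,0]$. The term containing $G''$ has a favourable sign, and in the limit
\[
c_v\ddt\int\zeta^2\Big(\log\frac{\tilde\vt}\vt\Big)_+\dy\le
C_N\int\zeta^2|A-\tilde A|\dy+\Big(\frac1{4\nu}+\omega\|\zeta'\|_\infty^2\Big)\int_\Pi p\dy .
\]
By \eqref{b1}, \eqref{b2} and the lower bound for $v$,
\[
\int\zeta^2s(t_*)\dy\ge\int\zeta^2s^*\dy-C_N\delta_*^{1/2}-o(1).
\]
We choose $\delta_*$ small, and then $K$ large enough for all $\ep\in\mathcal E$. This proves \eqref{E}.

\subsection{Energy of the inner stages}

Fix $k\le N$, and let $\Gamma=(y_k,y_*)$ and $\tau_{N+1}\le t\le\tau_k$. We show that almost no energy enters $\Gamma$, by bounding all the other parts of the energy from below.

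Every endpoint of a block or background layer outside $\Gamma$ is adjacent to a background layer or to a cushion of a stage $i<k$. This includes the endpoints of $\Gamma$. By Lemma \ref{L1}(c) and \eqref{sc},
\begin{equation}\label{Ib}
|I(t,\cdot)|\le CL_k^{1/4}\quad\mbox{at all these points.}
\end{equation}
As $u_0$ is constant between these points, \eqref{I} gives
\[
\frac12\int_{\Gamma^c}(u^2-u_0^2)\dy\ge\int_{\Gamma^c}u_0(u-u_0)\dy\ge-C(k+1)L_k^{1/4}.
\]
A layer $\Pi$ outside $\Gamma$ has initial pressure at most $C/L_{k-1}$, and $|\Pi|_t-|\Pi|_0\le CL_k^{2/3}$ by Lemma \ref{L1}(b). Thus \eqref{E} and convexity give
\[
\int_\Pi e\dy\ge(1-L_N)E_\Pi-CL_k^{2/3}/L_{k-1}.
\]
Finally, $\wo$ and $\wn$ have disjoint supports. Lemma \ref{L1}(d), applied with the components of $\wo$, shows that $\|w(t)\|_2^2\ge\|\wo\|_2^2-L_N$ if $\delta_*$ is small. Conservation of the total energy and \eqref{sc} now yield
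\begin{equation}\label{core}
\int_\Gamma\Big(\frac12u^2+e\Big)(t)\dy\le\int_\Gamma\Big(\frac12u_0^2+c_v\vt_0\Big)\dy+\frac12\|\wn\|_2^2+Cm_{k+2}.
\end{equation}

\subsection{Relative energy}\label{RE}

We prove \eqref{out}, together with the following statement, by downward induction on $k\le N$.
\begin{itemize}
\item[$(H_k)$] The mean values of $u(\tau_k)$ over the three blocks of stage $k$ differ from $V_1^\pm,V_2^\pm,V_3^\pm$ by at most $m_k^q$.
\end{itemize}
For $k=N$ we use case (B) with $r=r_N$ and $\Delta=m_N^a$. For $k<N$ we assume $(H_{k+1})$ and use case (A) with $\Delta=r_k$. Put $\eta=\Delta^q$. The choice of $a$ and $b$ gives $\Delta\le m_k^a$ and $m_{k+2}\le\eta^2$, and moreover
\begin{equation}\label{eta}
m_{k+1}^q+\|\wn\|_2^2\le C\eta\quad\mbox{in case (A)},\qquad m_{N+1}\le\eta^2\quad\mbox{in case (B)}.
\end{equation}

\subsubsection{The reference motion}

Rescale the solution of \eqref{N} by multiplying masses by $m_k$ and both lengths and times by $L_k$. Then $W_j(l)=m_kh_j(l/L_k)^{1-\gamma}$. Start it at $t_0=\tau_{k+1}$ with $Y_1(t_0)=X_0(y_k)$, so that it ends at $\tau_k$. The bounds for $U_i$, $\dot U_i$ and $\int\Lambda\dt$ in Lemma \ref{L2} are invariant under this scaling. With $\lambda_j=\dot l_j/l_j$ they imply
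\begin{equation}\label{lam}
|\lambda_j|\le C\Lambda,\qquad |\dot\lambda_j|+|\dot\Lambda|\le C\Lambda^2,\qquad \dot P_j=-\gamma\lambda_jP_j .
\end{equation}

Divide $\Gamma$ into intervals $B_i=(z_{i-1},z_i)$ of lengths $M_i$, $1\le i\le R$. These are the blocks of stage $k$, then in case (A) the blocks of stage $k+1$, and finally one interval $B_R$ containing all the remaining stages. The first $d$ intervals correspond to the point masses. To the others we assign constant velocities: $U_R=2$, and $U_5=V_2^\pm$, $U_6=V_3^\pm$ in case (A). By Lemma \ref{L2},
\begin{equation}\label{mono}
U_{j+1}\ge U_j\qquad\mbox{for }d\le j<R .
\end{equation}

Let $U=U_i$ on $B_i$, and let $Y=Y_i$ on $B_i$ for $i\le d$. For $1\le j<d$, let $\chi_j$ be the hat function with $\chi_j(z_j)=1$ supported in $[z_{j-1},z_{j+1}]$. Define
\[
P=\sum_jP_j\chi_j,\qquad g_j=\int\chi_jv\dy,\qquad J(t,y)=I(t,y_*)+\int_y^{y_*}(u-U)\dy' .
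\]
Thus $g_j$ is the distance between the centres of mass of $B_j$ and $B_{j+1}$. On $\Gamma$ we have
\begin{equation}\label{J}
U_t=-P_y,\qquad J_y=U-u,\qquad J_t=I_t-P .
\end{equation}

\subsubsection{Coercivity}

Let
\[
H=\frac12\sum_{i<R}M_iU_i(t_0)^2+\sum_jW_j(l_j(t_0))+C_0\eta .
\]
The first sum is the initial kinetic energy of the corresponding stages, because $V^\pm$ has the same energy as $(1,0,-1)$. Hence, by \eqref{core} and \eqref{eta}, we can fix $C_0$ so that $H\ge\int_\Gamma(\frac12u^2+e)+4\eta$ on $[t_0,\tau_k]$. Define
\begin{gather*}
\cN=H+\int_\Gamma\Big(\frac12U^2-uU\Big)\dy-\sum_j\big[W_j(l_j)-P_j(g_j-l_j)\big],\qquad
\cD=\int_{z_0}^{z_d}|X-Y|^2\dy,\\
n_j=\int\chi_je\dy-W_j(l_j)+P_j(g_j-l_j)+\eta .
\end{gather*}
On the $j$-th cushion of stage $k$ we have $\chi_j\ge1-L_k/m_k$. So \eqref{E} gives
\[
\int\chi_je\dy\ge(1-CL_k/m_k)\,W_j\Big(\int\chi_j^2v\dy\Big).
\]
By convexity, $W_j(\int\chi_j^2v)\ge W_j(l_j)-P_j(\int\chi_j^2v-l_j)$, and the right-hand side is at most $\gamma W_j(l_j)\le Cm_k$. Since $CL_k\le\eta$ and $\sum\chi_j\le1$, we obtain
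\begin{equation}\label{co}
n_j\ge P_j\int\chi_j(1-\chi_j)v\dy\ge0,\qquad \cN\ge\frac12\int_\Gamma|u-U|^2\dy+\sum_jn_j+\eta .
\end{equation}

For $i\le d$ we have $y_*-z_{i-1}\le CM_i$. By \eqref{Ib} and \eqref{co}, it follows that $|J|\le C(M_i\cN)^{1/2}$ on $B_i$. Hence
\begin{equation}\label{H}
\|(\chi_jJ)_y\|_2\le C\cN^{1/2},
\end{equation}
with a constant independent of the mass ratio $r_k$.

\subsubsection{Evolution}

By \eqref{J}, $-\int_\Gamma uU_t\dy=-\sum P_j\dot g_j$. Therefore
\[
\dot\cN=\int_\Gamma J_{ty}U\dy+\sum_j\dot P_j(g_j-l_j).
\]
Summing by parts, with the convention $U_0=U_{R+1}=0$, we get
\begin{equation}\label{dN}
\dot\cN=-\sum_{j=1}^{d-1}\lambda_j\big[l_jJ_t(z_j)+\gamma P_j(g_j-l_j)\big]-\dot{\mathcal B},
\end{equation}
where
\[
\mathcal B(t)=\sum_{j=0,\ d\le j\le R}\ \int_{t_0}^t(U_{j+1}-U_j)\,I_t(z_j)\dt' .
\]
Each $U_i$ has variation at most $C\log(1/\Delta)$. For $j=0$ and $j=R$ we integrate by parts and use \eqref{Ib}. For the other $j$, Lemma \ref{L1}(c) shows that $I(\cdot,z_j)$ is within $C\nu^{1/3}\le C\eta$ of a non-decreasing function, and we use \eqref{mono}. This gives
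\begin{equation}\label{B}
\mathcal B\ge-C\eta\log(1/\Delta).
\end{equation}

To control the brackets in \eqref{dN}, we introduce
\[
Q_j=\int\chi_jJv\dy-l_jJ(z_j)=-\int(\chi_jJ)_y(X-Y)\dy .
\]
By \eqref{H}, $|Q_j|\le C(\cN\cD)^{1/2}$. Differentiating the first expression, we find
\[
\dot Q_j+l_jJ_t(z_j)=(\gamma-1)\int\chi_je\dy-\int\chi_jPv\dy-\nu\dot g_j-\int(\chi_jJ)_y(u-U)\dy .
\]
The last term is $O(\cN)$ by \eqref{H}, and $\nu|\dot g_j|\le C\nu m_{k+1}^{-1/2}\le\cN$. On the support of $\chi_j$ we have $P-P_j=(P_{j\pm1}-P_j)(1-\chi_j)$, and on a shared block $\chi_j(1-\chi_j)=\chi_{j\pm1}(1-\chi_{j\pm1})$. So \eqref{co} gives $\int\chi_jPv\dy=P_jg_j+O(\cN)$. Since $(\gamma-1)W_j(l_j)=P_jl_j$,
\[
(\gamma-1)\int\chi_je\dy-P_jg_j=(\gamma-1)(n_j-\eta)-\gamma P_j(g_j-l_j).
\]
Altogether,
\begin{equation}\label{dQ}
l_jJ_t(z_j)+\gamma P_j(g_j-l_j)=-\dot Q_j+O(\cN).
\end{equation}

For a large constant $C_2$, the functional
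\[
\mathcal F=\cN-\sum_j\lambda_jQ_j+C_2\Lambda^2\cD
\]
is comparable to $\cN+\Lambda^2\cD$. Combining \eqref{lam}, \eqref{dN}, \eqref{dQ} and $|\dot\cD|\le C(\cN\cD)^{1/2}$, we arrive at
\begin{equation}\label{dF}
\dot{\mathcal F}\le C\Lambda\mathcal F-\dot{\mathcal B}.
\end{equation}

\subsubsection{Conclusion of the induction}

We check that $\mathcal F(t_0)\le C\eta$. On $(z_0,z_d)$, the difference $|X_0-Y(t_0)|$ is at most $CL_k^2$ outside the cushions of stage $k$. It is at most $CL_k$ on these cushions, whose total length is at most $3L_k$. With Lemma \ref{L1}(b) this gives $\cD(t_0)\le CL_k^3$. Hence, at time $t_0$,
\[
\Lambda^2\cD\le CL_k\le\eta,\qquad P_j|g_j-l_j|\le CL_k^{-1}(\cD/m_{k+1})^{1/2}\le\eta .
\]
Next, $|\int_{B_i}(u-U)(t_0)\dy|\le C\eta$ for $i<R$. For the blocks of stage $k$ this follows from \eqref{I} and Lemma \ref{L1}(c) with $\tau=\tau_{k+1}$. For those of stage $k+1$ it follows from $(H_{k+1})$ and \eqref{eta}. The interval $B_R$ contributes at most $CM_R^{1/2}\le C\eta$ to $\cN$. By the definition of $H$, we conclude that $\cN(t_0)\le C\eta$.

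Now \eqref{B}, \eqref{dF}, Gronwall's lemma and $\int\Lambda\dt\le C\log(1/\Delta)$ give
\[
\cN+\Lambda^2\cD\le\eta\,\Delta^{-C_1}\qquad\mbox{on }[t_0,\tau_k].
\]
The constant $C_1$ does not depend on $q$, $k$ or $N$, once $m_0$ is small. We fix $q=C_1+3$, so that $\cN+\Lambda^2\cD\le\Delta^3$.

As $\Delta\le m_k$, the mean velocities of the blocks of stage $k$ differ from the $U_i$ by at most $2\Delta$. By Lemma \ref{L2}, at time $\tau_k$ they differ from the $V_i^\pm$ by at most $C\Delta^\beta\le Cm_k^{2q}\le m_k^q$. This is $(H_k)$.

Moreover, $\cD\le4L_k^2\Delta^3$. By Chebyshev's inequality and Lemma \ref{L2}, on at least three quarters of $B_1$ the quantity $(X(\tau_k,y)-X_0(y_k))/L_k$ is within $0.01$ of $1+V_1^\pm/10$. This number is $0.875$ for the sign $+$ and $0.95$ for the sign $-$. Since $X$ increases in $y$, the integral
\[
\int\psi_k\vr(\tau_k)\dx=\int_0^1\psi_k(X(\tau_k,y))\dy
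\]
is at least $y_k+\frac34m_k$ in the first case and at most $y_k+\frac14m_k$ in the second. This is \eqref{out}, and Proposition \ref{P1} is proved.

\subsection{The asymptotic limit}

Let sequences $\ep_n\to0$ and $\delta_n\to0$ be given, together with a function $F:\mathbb N\to\mathbb N$ satisfying $F(n)\ge n$. We construct $w_0=\bar w+\sum_{\sigma\ge1}w^\sigma$ inductively, along with thresholds $\delta_*^\sigma$. Step $\sigma$ is as follows.
\begin{enumerate}
\item Choose $N_\sigma\ge\sigma$, larger than its predecessors, with $m_{N_\sigma}^{1/2}\le2^{-\sigma}\delta_*^{\sigma'}$ for all $\sigma'<\sigma$.
\item Let $\delta_*^\sigma$ be given by Proposition \ref{P1} for $N=N_\sigma$, the sign $(-1)^\sigma$, and $\wo=\bar w+\sum_{\sigma'<\sigma}w^{\sigma'}$.
\item Choose $n_\sigma>F(n_{\sigma-1})$ such that $|\ep_n|\le\delta_*^\sigma$ and $\delta_n\le\delta_*^\sigma$ for all $n\ge n_\sigma$.
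\item Let $w^\sigma$ be the function $\wn$ for $\mathcal E=\{\ep_n: n_\sigma\le n\le F(n_\sigma)\}$.
\end{enumerate}
Then $\|\sum_{\sigma'>\sigma}w^{\sigma'}\|_2\le\delta_*^\sigma$, so the proposition applies to $w_0$ for every $\sigma$. Also $\|w_0-\bar w\|_2^2\le2m_0$. Since $\bar\cU$ ranges over a dense set and $m_0$ is arbitrarily small, we have proved our main result.

\begin{Theorem}\label{T1}
Let $1<\gamma<2$. Let $\ep_n=(\nu_n,\mu_n,\omega_n)\to0$ and $\delta_n\to0$ be arbitrary sequences with positive entries, and let $F(n)\ge n$ be an arbitrary integer-valued function. Then there is a dense set of data $\cU_0\in\mathcal X$, with $v_0$ and $u_0$ bounded, having the following property.

There exist times $\tau_k\to0+$, smooth bounded functions $\varphi_k$ and indices $n_\sigma\to\infty$ such that the density of every $\delta_n$-solution with coefficients $\ep_n$ satisfies
\begin{equation}\label{main}
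(-1)^\sigma\int\varphi_k(x)\,\vr(\tau_k,x)\dx\ge1\qquad\mbox{whenever }n_\sigma\le n\le F(n_\sigma)\mbox{ and }k\le\sigma .
\end{equation}
The same holds for the weak solutions with initial state exactly $\cU_0$ given by Proposition \ref{P2}.
\end{Theorem}

The last sentence is justified in Section \ref{W}.

\begin{Corollary}
Take $F(n)=n^2$, and let $\vr_n$ be the densities of any solutions as in Theorem \ref{T1}. For every $\tau\in(0,1]$, neither $\vr_n$ nor $\frac1n\sum_{i\le n}\vr_i$ converges in $\mathcal D'((0,\tau)\times\mathbb R)$. The same is true of their expectations if the $\delta_n$-solutions are chosen at random. Young measures generated along subsequences of $(n_{2\sigma})$ and of $(n_{2\sigma+1})$ have different barycentres.
\end{Corollary}

\begin{proof}
Fix $k$ with $\tau_k<\tau$. The functions $t\mapsto\int\varphi_k\vr_n\dx=\int\varphi_k(X_n)\dy$ are uniformly bounded and uniformly Lipschitz. So \eqref{main} holds with $\frac12$ in place of $1$ on a fixed neighbourhood of $\tau_k$. This inequality is linear in $\vr$, and the indices between $n_\sigma$ and $n_\sigma^2$ carry asymptotically all the weight of the Ces\`aro mean of order $n_\sigma^2$. Finally, $\int\vr_n|\log\vr_n|\dx\le C$, so the density component of a barycentre is the weak limit of the densities.
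\end{proof}

\section{Weak solutions with the exact datum}\label{W}

It remains to remove the perturbation of the datum. Our notion of weak solution is the Lagrangian counterpart of the one used in \cite{BF}. We require that $v,\vt>0$ a.e., that the first three equations of \eqref{L} hold in the sense of distributions with the given initial data, that \eqref{S} holds likewise with ``$\ge$'', and that the total energy equals its initial value for a.a.\ $t$.

\begin{Proposition}\label{P2}
Let $\cU_0$ be a datum constructed in Section \ref{V}, and fix $\ep$. Every sequence of $\delta$-solutions with $\delta\to0$ has a subsequence converging in $L^1((0,1)^2)$ to a weak solution with initial state $\cU_0$. Along this subsequence, $X$ converges uniformly.
\end{Proposition}

\begin{proof}
Constants may now depend on $\ep$ and $\cU_0$. By Lemma \ref{L1}(a) and the Cauchy--Schwarz inequality, $\sqrt\vt$ is bounded in $L^2_tW^{1,1}_y$. Hence $\vt$ is bounded in $L^1_tL^\infty_y$ and in $L^2_{t,y}$. Integrating $\nu v_t=\vt-vI_t$ gives
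\begin{equation}\label{rep}
v={\rm e}^{-I/\nu}\Big(v(0)+\frac1\nu\int_0^t{\rm e}^{I/\nu}\vt\dt'\Big),\qquad\mbox{whence}\qquad cv(0)\le v\le C .
\end{equation}
It follows that $u$, $w$ and $\log(1+\vt)$ are bounded in $L^2_tW^{1,1}_y$. The fluxes $p$, $u_y/v$, $w_y/v$, $\vt_y/v$ and the entropy production are bounded in $L^1$. By the equations, the time derivatives of $u$, $w$ and $\log(1+\vt)$ are then bounded in $L^1_tH^{-2}_y$.

By the Aubin--Lions--Simon lemma \cite{Si}, these three functions converge in $L^2$ and a.e.\ along a subsequence. In particular $\vt$ converges in $L^1$. The impulse is bounded in $L^\infty\cap W^{1,1}((0,1)^2)$, so we may assume that it converges a.e. Then $v$ converges in $L^1$ by \eqref{rep}. The bound $v\le C$ and Lemma \ref{L1}(a) make $X$ equicontinuous.

By \eqref{I} and \eqref{rep}, $\int_0^1p\dt\le C(1+|\log v(0)|)$, so $p$ does not concentrate at $y_*$. Away from $y_*$ it is bounded in $L^2$. Thus $\sqrt p$ and $\sqrt{v\vt}$ converge strongly in $L^2$. The quantities $(u_y,w_y,\vt_y)/\sqrt{v\vt}$ converge weakly in $L^2$. Multiplying them by $\sqrt{v\vt}$ and by $\sqrt p$ identifies the limits of the gradients and of the fluxes. The entropy production is weakly lower semicontinuous.

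To pass to the limit in $s$, test the equation for $\log\vt$ with its negative part $(\log\vt)_-$. The conduction terms have a favourable sign, so
\[
\frac{c_v}2\ddt\int(\log\vt)_-^2\dy\le\frac1{4\nu}\int p\,(\log\vt)_-\dy .
\]
We have $(\log\vt)_-\le(\log(\vt/v(0)))_-+|\log v(0)|$ and $p\le C\vt/v(0)$. Hence the integrand on the right is at most $C+p|\log v(0)|$, whose space-time integral is at most $C\int(1+\log^2v(0))\dy\le C$. Therefore $\log\vt$ is bounded in $L^\infty_tL^2_y$, and so is $\log v$ by \eqref{rep}. The limit has $v,\vt>0$ a.e., and $s$ converges in $L^1$. All the relations in the definition now pass to the limit.
\end{proof}

For $\ep=\ep_n$, all but finitely many members of such a sequence are $\delta_n$-solutions. Since $\int\varphi_k\vr\dx=\int\varphi_k(X)\dy$ and $X$ converges uniformly, every limit satisfies \eqref{main}. This completes the proof of Theorem \ref{T1}. We do not claim uniqueness of these weak solutions for fixed $\ep$; the conclusion holds for all of them.

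\end{document}
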